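\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbf K}
\newcommand{\bp}{\mathbf p}
\newcommand{\by}{\mathbf y}
\newcommand{\bc}{\mathbf c}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\frs}{\mathfrak s}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathbf 1}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\step}[1]{\par\smallskip\noindent\textsc{Step~#1.}}

\begin{document}

\title[Cluster sizes above $p_c$]{Sharp asymptotics of the cluster size distribution for planar percolation above $p_c$}
\author{Claude}
\date{Autonomous unpublished manuscript}

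\begin{abstract}
We prove that for Bernoulli bond percolation on the square lattice, at every $p\in(p_c,1)$, the cluster of a given site has exactly $n$ sites with probability $\Psi n^{-1/4}\e^{-c\sqrt n}(1+o(1))$. The rate $c$ was known from the Wulff construction. The prefactor confirms the exponent $5/4$ for cluster numbers predicted by Lubensky and McKane. We also show that the boundary of such a cluster deviates from the Wulff shape by a distance of exact order $n^{1/4}$. The proof carries the irreducible decomposition of Ornstein--Zernike theory around a closed contour.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Droplet theory \cite{La,GNW} describes a large island of the wrong phase by its surface energy, corrected by a universal power of its volume which comes from the vibrations of the surface. For planar supercritical percolation, Lubensky and McKane \cite{LM} predicted in this way that the number per site of clusters of size $n$ behaves like $n^{-5/4}\e^{-c\sqrt n}$. The argument is a formal expansion around a saddle point of a functional integral.

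Here we prove this prediction in the whole supercritical phase, including convergence of the amplitude. The main tool is the idea behind the Ornstein--Zernike theory of Campanino, Ioffe and Velenik \cite{CIV1}: coarse graining shows that a long connection is a string of small irreducible pieces, and sharp asymptotics then become a local limit problem. Our connection is closed and turns through all directions. Moreover, the constraint is on the random number of sites attached to it from the inside.

\subsection{The model}
Each bond of the square lattice is open with probability $p\in(1/2,1)$, independently of the others. Let $\cC$ be the open cluster of a fixed site $o$, and set
\[
\theta=\PP(|\cC|=\infty),\qquad
\sigma^2=\sum_x\operatorname{Cov}\bigl(\1_{\{o\leftrightarrow\infty\}},\1_{\{x\leftrightarrow\infty\}}\bigr)\in(0,\infty).
\]
We mostly work on the dual lattice, which we take to be $\Z^2$. The original sites are then unit squares, called \emph{cells}. An edge of $\Z^2$ is \emph{occupied} if the bond crossing it is closed. Occupied edges form a subcritical percolation, and from now on $\leftrightarrow$ refers to them. The inverse correlation length and the Wulff shape are
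\[
\xi(x)=-\lim_{k\to\infty}\tfrac1k\log\PP(0\leftrightarrow[kx]),\qquad
\K=\{t\in\R^2:\ t\cdot x\le\xi(x)\ \text{for all }x\}.
\]
Both have the symmetries of the square. We write $|\K|$ for the area of $\K$, and $\kappa=2\sqrt{|\K|}$. Distances are measured in the supremum norm. The following facts are known.

\smallskip\noindent\textbf{(F1)} $\xi$ is a norm, $\PP(0\leftrightarrow x)\le\e^{-\xi(x)}$, and the BK inequality holds \cite{Gr}.

\smallskip\noindent\textbf{(F2)} The occupied cluster of $0$ has $k$ or more edges with probability at most $C\e^{-ck}$ \cite[Chapter~6]{Gr}.

\smallskip\noindent\textbf{(F3)} $\partial\K$ is analytic, with strictly positive curvature \cite{CI}. Hence $\xi$ is analytic off the origin. For $t\in\partial\K$ the \emph{surcharge} $\frs_t(x)=\xi(x)-t\cdot x\ge0$ is subadditive and vanishes only along the outer normal at $t$.

\smallskip\noindent\textbf{(F4)} A closed rectifiable curve of signed area $A>0$ has $\xi$-length at least $\kappa\sqrt A$. Equality holds only for a dilated translate of $\partial\K$, run through once counterclockwise \cite{Bu,DKS}. (For curves with self-intersections, apply Wulff's inequality to the level sets of the winding number.)

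\subsection{The results}
\begin{bigthm}\label{A}
For every $p\in(1/2,1)$ there is $\Psi=\Psi(p)\in(0,\infty)$ such that, as $n\to\infty$,
\begin{equation}\label{main}
\PP(|\cC|=n)=\frac{\Psi}{n^{1/4}}\,\exp\Bigl\{-\kappa\sqrt{n/\theta}\Bigr\}\,(1+o(1)).
\end{equation}
\end{bigthm}

The number of $n$-clusters per site is $\PP(|\cC|=n)/n$, so this is the prediction of \cite{LM}. Summation of \eqref{main} also gives
\[
\E\bigl[|\cC|^k;\,|\cC|<\infty\bigr]=2\Psi\,\Gamma(2k+\tfrac32)\,(\theta/\kappa^2)^{k+3/4}\,(1+o(1)),\qquad k\to\infty .
\]
These moments are, up to sign, the derivatives of the percolation free energy at the essential singularity found by Kunz and Souillard \cite{KS}.

The same analysis determines the size of the shape fluctuations. Let $\gamma$ be the occupied circuit which bounds $\cC$ from outside. With $d_H$ the Hausdorff distance, set $\Delta(R)=\min_{z\in\R^2}d_H(\gamma,\,z+R\,\partial\K)$.

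\begin{bigthm}\label{B}
Let $p\in(1/2,1)$ and $R_n=\sqrt{n/(\theta|\K|)}$. Then
\[
\lim_{\epsilon\to0}\ \liminf_{n\to\infty}\ \PP\bigl(\epsilon n^{1/4}\le\Delta(R_n)\le\epsilon^{-1}n^{1/4}\ \big|\ |\cC|=n\bigr)=1 .
\]
\end{bigthm}

That large finite clusters have a cost of surface order goes back to \cite{KS,ADS}. Alexander, Chayes and Chayes \cite{ACC} identified the rate in \eqref{main} and the limit shape, and Alexander \cite{Al1} gave quantitative versions. See \cite{Ce} for three dimensions and \cite{DKS,IS} for the planar Ising model. The errors in these works are too large to detect any power of $n$.

For circuits conditioned to enclose a large area, the local roughness is well understood \cite{Al2,Ha}. For the global distance to a Wulff shape of radius $R$, the best bound we know of is $R^{2/3}$ up to logarithms \cite{Al2}. Theorem~\ref{B} gives the exact order $R^{1/2}$.

The closest earlier result is due to Hryniv and Ioffe \cite{HI}, who found sharp asymptotics for self-avoiding polygons of a given area. From their work, and from that of Dobrushin and Hryniv \cite{DH}, we take the idea of treating an area constraint by a slowly varying tilt along directed arcs. Polygons have neither branches nor a random interior, and we use no result of these two papers.

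Our skeleton and surcharge estimates are adapted from \cite{CIV1,CI}, and the treatment of branches follows \cite{CIV2}. Sharp asymptotics are also known for the probability that two distant sites lie in one finite cluster: see \cite{CIL} for the plane and the recent papers \cite{AK,FH} for $d\ge3$. The clusters there are thin and do not govern the distribution of $|\cC|$.

\subsection{Probabilistic picture behind the exponent}
Cut a contour of radius $R$ into four arcs, each directed along a coordinate axis. After a tilt, an arc is a random walk. Its transversal displacement fluctuates on the scale $R^{1/2}$ and the area under it on the scale $R^{3/2}$, so prescribing both costs a factor $R^{-2}$.

The four cutting points have one free coordinate each, and two of these coordinates merely translate the contour. Three of the four areas are free once their sum is fixed. Contours of a given area $N\asymp R^2$, counted up to translation, should therefore carry the prefactor
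\[
(R^{-2})^4\,(R^{1/2})^2\,(R^{3/2})^3=R^{-5/2}\asymp N^{-5/4}.
\]
The cluster inside has $\theta N$ sites, up to a boundary term and a Gaussian term, both of order $R$. A change of $N$ by $O(R)$ changes $\kappa\sqrt N$ by $O(1)$, so these terms affect only the amplitude.

\subsection{Organization of the paper}
Section~\ref{ren} represents the dual cluster around $\cC$ as a necklace of irreducible pieces. Section~\ref{formula} derives Theorems~\ref{A} and~\ref{B} from this representation and from two local limit theorems, which are proved in Sections~\ref{chains} and~\ref{bulk}. Positive constants $c,C$ may change from line to line.

\section{Renormalization}\label{ren}
We first express $\PP(|\cC|=n)$ as a sum over dual clusters. The basic estimate, Theorem~\ref{gap}, says that a long connection has cut vertices of several prescribed kinds. It gives exponential tails for the irreducible pieces, and it leads to the decomposition of closed contours in Theorem~\ref{neck}.

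\subsection{Droplets}
An \emph{animal} is a finite connected subgraph $G$ of $\Z^2$. Let $|G|$ be its number of edges and $\partial G$ the set of the other edges with an end point in $G$. The probability that $G$ is an occupied cluster is $W(G)=(1-p)^{|G|}p^{|\partial G|}$. Put $w(G)=p^{-4}W(G)$. If $G$ and $G'$ share exactly one vertex $v$, and no vertex of $G\setminus v$ is a neighbour of a vertex of $G'\setminus v$, then
\begin{equation}\label{glue}
w(G\cup G')=w(G)\,w(G').
\end{equation}
Indeed, only the four edges at $v$ are counted twice, each with one superfluous factor $p$.

A \emph{droplet} $(D,F)$ is an animal $D$ together with one of its bounded faces $F$, viewed as a set of cells. We write $\gamma$ for the circuit of $D$ which bounds $F$ from outside. The \emph{centre} of the droplet is that of the smallest coordinate rectangle containing $\gamma$. Let $Z_N$ be the sum of $W(D)$ over translation classes of droplets with $|F|=N$, and let $\mathsf P_N$ be the corresponding probability measure, with expectation $\mathsf E_N$.

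By planar duality, finite open clusters correspond bijectively to droplets for which $D$ is an occupied cluster. Given $D$, the edges with no end point in $D$ are still independent. Denote their law by $\PP_D$. The open cluster attached to $(D,F)$ has $X=\sum_{x\in F}\eta_x$ sites, where $\eta_x$ indicates that no occupied circuit in the interior of $F$ surrounds $x$. Therefore
\begin{equation}\label{rep}
\PP(|\cC|=n)=n\sum_{N\ge n}Z_N\,\mathsf E_N\bigl[\PP_D(X=n)\bigr].
\end{equation}

For $r<\sqrt N/3$ define $\eta^r_x\ge\eta_x$ by admitting only circuits which stay within distance $r$ of $x$. Any such circuit which avoids $D$ lies in $F$. Thus $\E_D\eta^r_x$ depends only on the part of $D$ within distance $r$ of $x$. Let $\theta_r$ be its value when this part is empty. The \emph{boundary term} and its truncation are
\[
B=\sum_{x\in F}(\E_D\eta_x-\theta),\qquad B_r=\sum_{x\in F}(\E_D\eta^r_x-\theta_r).
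\]
By (F2), both summands lie in $[0,C\e^{-c\operatorname{dist}(x,D)}]$, and they differ by at most $C\e^{-cr}$. Hence
\begin{equation}\label{Bbound}
0\le B\le C|D|,\qquad |B-B_r|\le C\e^{-cr}|D| .
\end{equation}

\subsection{Break points and corners}
Let $G$ be an animal or a set of vertices, and let $Q=[0,\infty)^2$. A vertex $v\in G$ is
\begin{itemize}
\item a \emph{break point} if it is the only vertex of $G$ in its column;
\item a \emph{record} if it is a break point and no vertex to its left is higher than $v$;
\item a \emph{horizontal corner} if it is a break point and $G\subset(v+Q)\cup(v-Q)$;
\item a \emph{vertical corner} if it is alone in its row and $G\subset(v+Q)\cup(v-Q)$.
\end{itemize}
Horizontal corners are records. Reflection in the diagonal exchanges the two kinds of corners.

\begin{thm}\label{gap}
Fix a compact set of directions in the open half-plane $\{x_1>0\}$. There are $\nu,C>0$ with the following property. Let $x\in\Z^2$ have its direction in this set, and let $J\subset(0,x_1)$ be an interval of length at least $x_1/3$. Then the probability that some occupied animal contains $0$ and $x$ and has no break point with abscissa in $J$ is at most
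\[
C\e^{-\xi(x)-\nu|x|}.
\]
If the directions lie in the interior of $Q$, the same holds for horizontal corners and for vertical corners.
\end{thm}

The event in question is increasing, so it can be used in the BK inequality. The proof is given in Subsection~\ref{gapproof}.

\subsection{Irreducible pieces and junctions}
The right half of $\partial\K$ consists of the points $t(\tau)=(\varphi(\tau),\tau)$. The function $\varphi$ is even, and it is analytic with $\varphi''<0$ for $|\tau|<\varphi(0)$. The outer normal at $t(\tau)$ is $(1,-\varphi'(\tau))$. Define $b>0$ by $\varphi(b)=b$ and put $t_*=(b,b)$. By symmetry $\varphi'(b)=-1$, and the lower half of $\partial\K$ is the graph $y=-\varphi(x)$. Fix $b'\in(b,\varphi(0))$ and let $I=[-b',b']$.

A \emph{chain} is an animal with a unique leftmost vertex and a unique, different, rightmost vertex. These are its initial and terminal points. A chain with no other break points is a \emph{piece}. Every chain is in a unique way a concatenation of pieces, and by \eqref{glue} its weight $w$ is the product of their weights.

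We also need a way to pass from a horizontal chain to a vertical one. A \emph{junction} from $u$ to $v$ at \emph{level} $\ell\in\Z$ is an animal such that
\begin{enumerate}
\item $u$ is its unique leftmost vertex, $v$ is its unique highest vertex, and $u_2\le\ell<v_2$;
\item every row strictly between $\ell$ and $v_2$ contains at least two of its vertices;
\item $u$ is its only record of ordinate at most $\ell$.
\end{enumerate}
The level is part of the data. For chains and junctions, $V$ denotes the terminal point minus the initial point. Sums over pieces $\lambda$ and junctions $\zeta$ are taken up to translation.

\begin{lem}\label{tails}
There is $\nu>0$ such that
\begin{equation}\label{tail}
\sup_{\tau\in I}\sum_\lambda w(\lambda)\,\e^{t(\tau)\cdot V(\lambda)+\nu\diam\lambda}<\infty,\qquad
\sum_\zeta w(\zeta)\,\e^{t_*\cdot V(\zeta)+\nu\diam\zeta}<\infty .
\end{equation}
For $\tau\in I$, the weights $P_\tau(\lambda)=w(\lambda)\e^{t(\tau)\cdot V(\lambda)}$ sum to one.
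\end{lem}

\begin{proof}
Let $t=t(\tau)$. The pieces with $V=x$ have total weight at most $C\e^{-t\cdot x-c|x|}$. For directions near the normals at $t(I)$ this is Theorem~\ref{gap}, and for other directions $\frs_t(x)\ge c|x|$.

The same bound holds for junctions with $t=t_*$. Indeed, a junction from $0$ to $x$ has no horizontal corner with ordinate in $(0,\ell)$ and no vertical corner with ordinate in $(\ell,x_2)$. One of these intervals has length at least $x_2/2$, so the reflected Theorem~\ref{gap} applies when $x$ is near the diagonal direction. There are $x_2$ choices of $\ell$.

This controls the terms of \eqref{tail} with diameter at most $M|V|$. If $M$ is large, (F2) controls the rest.

Let $f(t)=\sum_\lambda w(\lambda)\e^{t\cdot V(\lambda)}$, and let $h(x)$ be the total weight of chains with $V=x$. Then $\sum_xh(x)\e^{t\cdot x}=\sum_{j\ge1}f(t)^j$. This is finite in the interior of $\K$, so $f(t(\tau))\le1$. Suppose that $f(t)<1$ for $t=t(\tau)$. By \eqref{tail}, $f<1$ near $t$, and so $h(x)\le C\e^{-t\cdot x-c|x|}$. Let $x\to\infty$ along the normal at $t$. By Theorem~\ref{gap} and (F2), at least half of $\PP(0\leftrightarrow x)$ comes from clusters with at most $M|x|$ edges which have break points $u$ and $v$ over the first and the last third of $(0,x_1)$. Cutting there, we get
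\[
\PP(0\leftrightarrow x)\le C|x|^4\max_{u,v}\e^{-\xi(u)}h(v-u)\e^{-\xi(x-v)}\le C\e^{-\xi(x)-c|x|}.
\]
This contradicts the definition of $\xi$.
\end{proof}

Write $V(\lambda)=(k,y)$, let $E_\tau$ be the expectation over independent pieces of law $P_\tau$, and set $\mu(\tau)=E_\tau k$. Differentiating $\sum_\lambda P_\tau(\lambda)=1$ gives
\begin{equation}\label{drift}
E_\tau y=-\varphi'(\tau)\,\mu(\tau).
\end{equation}

The end points of a chain or a junction have degree one and lie on its unbounded face. The \emph{left walk} starts at the initial point and follows the boundary of this face, keeping the face on its left, up to the terminal point. For a chain we let $A=\int x\,dy\in\Z$, integrated along the left walk. For a piece or a junction starting at $0$ we call this integral $\alpha$. Adding three segments turns a left walk into the boundary of a bounded face, so $|\alpha|\le C\diam^2$. A piece which starts at abscissa $j$ contributes $jy+\alpha$ to $A$.

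\subsection{Necklaces}
Given $N$, define $R$ by $N=|\K|R^2$, so that $\kappa\sqrt N=2|\K|R$. The \emph{data} of a chain from $Rz_0$ to $Rz_1$ with $A=R^2a$ are $\bp=(z_0,z_1,a)$. The bottom arc $\Gamma_*=\{(x,-\varphi(x)):|x|\le b\}$ of $\partial\K$ corresponds to
\[
\bp_*=\bigl((-b,-b),(b,-b),a_*\bigr),\qquad a_*=-\int_{-b}^bx\varphi'(x)\,dx=\tfrac14|\K|-b^2 .
\]
Fix a small square $\mathcal S$ centred at $(b,-b)$. We require that $\mathcal S\subset\{x>b/2,\,y<0\}$, and that near $\mathcal S$ the slope of $\partial\K$ lies in $[1/2,2]$. Let $\delta>0$ be much smaller than $\mathcal S$. A chain is \emph{admissible} if its pieces have diameters at most $\delta R$, and none of its vertices of abscissa at least $bR/2$ is higher than its terminal point.

For $i\in\Z/4\Z$, \emph{frame} $i$ is the coordinate system rotated through $i\pi/2$. Consider sequences $(\chi_1,\zeta_1,\dots,\chi_4,\zeta_4)$ with the following properties, those of $\chi_i$ and $\zeta_i$ being read in frame $i$.

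\smallskip\noindent\textbf{(N1)} $\chi_i$ is an admissible chain from $v^{i-1}$ to $u^i$, and its data satisfy $|\bp_i-\bp_*|\le\delta$.

\smallskip\noindent\textbf{(N2)} $\zeta_i$ is a junction from $u^i$ to $v^i$ at level $\ell=-\lfloor bR\rfloor$, of diameter at most $\delta R$.

\smallskip\noindent\textbf{(N3)} The closed walk formed by the eight left walks has signed area $N$.

\smallskip\noindent\textbf{(N4)} $\chi_i$ lies within distance $\delta R$ of $R\Gamma_*$.

\smallskip\noindent We call such a sequence a \emph{necklace}.

\begin{thm}\label{neck}
Let $\delta$ be small and $R$ large.

\noindent{\rm(a)} The union $D$ of a necklace and its face $F$ containing the origin form a droplet with $|F|=N$ and $W(D)=\prod_iw(\chi_i)w(\zeta_i)$. Different necklaces give different droplets.

\noindent{\rm(b)} There are $\epsilon_0,c>0$ such that the droplets with $|F|=N$ and centre within $\epsilon_0R$ of the origin which do not come from a necklace have total weight at most $\e^{-(2|\K|+c)R}$.
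\end{thm}

\begin{proof}
(a) The chains $\chi_i$ and $\chi_{i+1}$ can come close only inside the square $R\mathcal S$ of frame $i$. There $\chi_i\subset u^i-Q$, whereas $v^i$ is strictly above and to the right of $u^i$, and $\chi_{i+1}\setminus v^i$ is strictly above $v^i$. Together with property (1) of junctions, this shows that consecutive elements meet as in \eqref{glue}, and that other pairs neither meet nor are adjacent. Each of the eight common vertices accounts for one factor $p^{-4}$, which gives the weight. These vertices have degree two in $D$, so the walk in (N3) is the boundary of a face. It winds once around the origin, hence $|F|=N$.

Let $D_i$ be the set of vertices of $D$ in $R\mathcal S$, in frame $i$. By admissibility and properties (1)--(3),
\begin{equation}\label{cut}
\parbox{0.84\textwidth}{$v^i$ is the lowest vertex of $D_i$ above level $\ell$ which is alone in its row, and $u^i$ is the rightmost record of ordinate at most $\ell$ of the set $D_i^-=\{z\in D_i:z_2\le v^i_2\}$.}
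\end{equation}
Thus $D$ determines the eight cutting points, and with them the necklace.

(b) We call a set of droplets negligible if its weight obeys a bound of the stated form. By (F2) we may assume $|D|\le MR$. A configuration then contains at most $CR^2$ of the droplets considered, so it is enough to bound the probability that one exists. Take a large integer $m$, put $\rho=1/m$ and $\epsilon_0=\rho^3$, and cut $\partial\K$ into $m$ arcs of equal length.

\step1 Join every $\lceil\sqrt R\,\rceil$-th vertex of $\gamma$, counterclockwise, by a closed polygon. Its signed area is at least $N-CR^{3/2}$, and there are $\e^{o(R)}$ possible polygons. By (F1), for each $\epsilon>0$ it is negligible that the polygon has $\xi$-length above $(2|\K|+\epsilon)R$.

On curves of bounded length, the signed area is continuous and the $\xi$-length is lower semicontinuous under uniform convergence. By (F4) and the Arzel\`a--Ascoli theorem, for small $\epsilon$ the remaining polygons, rescaled and suitably parametrized, are uniformly close to a translate of $\partial\K$. Since the centre is within $\rho^3R$ of the origin, we may assume the following. The circuit $\gamma$ consists of consecutive paths $\gamma_j$ from $z_j$ to $z_{j+1}$, $j\in\Z/m\Z$, and $\gamma_j$ follows the $j$-th arc of $R\,\partial\K$, end points included, to within $3\rho^3R$.

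\step2 By smoothness, the $\xi$-length of each arc exceeds that of its chord by $O(\rho^3)$. Hence
\[
\sum_j\xi(z_{j+1}-z_j)\ge(2|\K|-C\rho^2)R .
\]
There are polynomially many choices of the $z_j$. A \emph{branch} is a connected component of the edges of $D$ outside $\gamma$. By BK, a branch of diameter above $\rho^{3/2}R$ costs an extra factor $CR^2\e^{-c\rho^{3/2}R}$. This is negligible when $\rho$ is small.

Let $G_j$ be the union of $\gamma_j$ and the branches which meet it. It has no edge in common with the other paths $\gamma_{j'}$. Fix a frame and an arc of the lower half of $\partial\K$ over $I$. By BK and Theorem~\ref{gap}, it costs an extra factor $C\e^{-c\rho R}$ for $G_j$ to have no break point over the middle third of its chord. This is negligible too. For arcs which meet $\mathcal S$, the same applies to both kinds of corners.

All vertices of $D$ outside $G_j$ now lie within $2\rho^{3/2}R$ of the other arcs. So the break points just found are break points of the part of $D$ in the lower half-plane, and the corners, when they lie in $R\mathcal S$, are corners of $D_i$. Points of each kind occur at spacings at most $C\rho R$.

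\step3 Define $v^i$ and $u^i$ by \eqref{cut}. By Step~2 they exist and lie within $C\rho R$ of $R(b,-b)$. Let $\zeta_i$ be the subgraph of $D$ on $\{z\in D_i^-:z_1\ge u^i_1\}$. Inside $R\mathcal S$, an edge of $D$ can leave $D_i^-$ only at $v^i$, and an edge within $D_i^-$ can leave $\zeta_i$ only at $u^i$. Hence $D$ is the union of eight subgraphs $\chi_i,\zeta_i$ which meet cyclically in the points $u^i,v^i$. The circuit $\gamma$ winds around the origin, so it crosses each subgraph from one end point to the other. Since $D$ is connected, so is each subgraph.

As $u^i$ is a record of $D_i^-$, all vertices of $D_i^-$ above level $\ell$ belong to $\zeta_i$, and every record of $\zeta_i$ is a record of $D_i^-$. So \eqref{cut} makes $\zeta_i$ a junction. The end points of $\chi_i$ are its unique extreme vertices, and its vertices of abscissa at least $bR/2$ are not higher than $u^i$. Inside the squares this follows from \eqref{cut}, and outside them from the closeness of $D$ to $R\,\partial\K$.

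Finally, pieces and junctions have diameters at most $C\rho R$, and $\chi_i$ lies within $C\rho R$ of $R\Gamma_*$. Since $A$ is determined by the area of the region above the chain, $|\bp_i-\bp_*|\le C\rho$. For $\rho\ll\delta$ we have obtained a necklace.
\end{proof}

\subsection{Proof of Theorem~\ref{gap}}\label{gapproof}
Call a vertex \emph{good} if it is of the required kind and has its abscissa in $J$. A good vertex of the cluster of $0$ and $x$ is good for every sub-animal containing $0$ and $x$. So we have to bound the total $W$-weight of animals $G\ni0,x$ without good vertices. By (F2) we may assume $|G|\le M|x|$.

Take $t\in\partial\K$ with $t\cdot x=\xi(x)$. Choose an integer $m\ge2$ such that the given directions are interior to the cone $\cY$, where $\cY=\{|y_2|\le my_1\}$ in the case of break points and $\cY=\{y_1/m\le y_2\le my_1\}$ in the case of corners. We take $\epsilon$ small, and then an integer scale $L$ large.

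\step1 \emph{Skeletons.} Select a self-avoiding path from $0$ to $x$ in $G$. Put $z_0=0$, let $z_{j+1}$ be the first point after $z_j$ at distance $L$ from $z_j$, and finish with $z_l=x$. Then $l\le M|x|/L+1$. Assign each branch, that is, each component of the edges off the path, to one sub-path $[z_j,z_{j+1}]$ which it meets. Let $b_j$ be the largest diameter of a branch assigned to it, or $0$ if there is none. Put $c_j=\frs_t(z_{j+1}-z_j)+b_j$.

By BK and (F2), given values of all $z_j,b_j$ have probability at most
\[
\e^{-\xi(x)}\prod_{j<l}CL^2\e^{-c\,c_j}.
\]
Hence $\sum_jc_j>\epsilon^2|x|$ has probability at most $\e^{-\xi(x)-c\epsilon^2|x|}(CL^4)^{M|x|/L+1}$. For large $L$ this case can be discarded.

\step2 \emph{Cone points.} Call $j<l$ \emph{calm} if $\sum_{|i-j|\le h}c_i\le\epsilon L(2h+1)$ for all $h\ge0$. By the Hardy--Littlewood maximal inequality on $\Z$, at most $3\epsilon|x|/L$ indices are not calm. Let $j$ be calm and $j<i=j+h<l$. Then
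\[
\frs_t(z_i-z_j)\le3\epsilon Lh,\qquad t\cdot(z_i-z_j)\ge(c-3\epsilon)Lh,
\]
and the $i$-th sub-path and its branches lie within $L+3\epsilon Lh$ of $z_i$. If $\epsilon$ is small and $h\ge1/\epsilon$, then by (F3) they lie in $z_j+\cY$. The case $i<j$ is symmetric. So, for an integer $r=r(\epsilon,L)$,
\begin{equation}\label{cone}
G\subset z_j+\bigl([-r,r]^2\cup\cY\cup(-\cY)\bigr).
\end{equation}

Put $r_1=10mr$. Choose $r_2>mr_1+2$ such that, for $y\in\cY$ with $|y|\ge r_2$, the square of radius $mr_1+2$ around $y$ lies in the open right half-plane (for corners, in the interior of $Q$). Any $L$ consecutive columns over $J$ contain a skeleton point. If $\epsilon$ is small, we can therefore select $\lfloor c|x|\rfloor$ calm points whose abscissae lie in $J$, at distances at least $10r_2$ from each other and from the ends of $J$.

\step3 \emph{Surgery.} Place a selected point at the origin. By \eqref{cone}, the part of $G$ in the strip $|y_1|\le r_1$ lies within distance $mr_1$, and it meets the sides of the strip inside the two segments $\pm(\cY\cap\{y_1=r_1\})$. Delete the vertices with $|y_1|<r_1$. Add the two segments, and the path from $-(r_1,r_1)$ to $(r_1,r_1)$ which alternately makes two steps right and two steps up. The result is an animal containing $0$ and $x$, and $(1,0)$ is a break point of it. In the case of corners, $(1,0)$ is a horizontal corner and $(2,1)$ is a vertical corner.

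Perform this operation at a set $\Sigma$ of $k$ selected points, obtaining $G^\Sigma$. Then $W(G)\le C^kW(G^\Sigma)$. By \eqref{cone} and the choice of $r_2$, the operations do not destroy each other's good vertices. For the same reason, a good vertex of $G^\Sigma$ farther than $r_2$ from $\Sigma$ would be good for $G$, so there is none. Thus $G^\Sigma$ determines $\Sigma$, and then $G$, up to $C^k$ choices. It follows that
\[
\binom{\lfloor c|x|\rfloor}{k}\sum_GW(G)\le C^{2k}\,\PP(0\leftrightarrow x)\le C^{2k}\e^{-\xi(x)}.
\]
Taking $k$ to be a small multiple of $|x|$ proves the theorem.\qed

\section{The droplet formula}\label{formula}
Theorem~\ref{neck} reduces $Z_N$ to a sum over four chains and four junctions. We state the local limit theorems for chains and for the volume, study the resulting finite-dimensional variational problem, and evaluate the sum by Laplace's method.

\subsection{Two local limit theorems}
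For $\bp=((x_0,y_0),(x_1,y_1),a)$ near $\bp_*$ let
\begin{equation}\label{S}
S(\bp)=\max_{\tau,H}\Bigl\{\tau(y_1-y_0)+Ha+\int_{x_0}^{x_1}\varphi(\tau+Hx)\,dx\Bigr\}.
\end{equation}
The function in braces has a negative definite Hessian in $(\tau,H)$, and for $\bp=\bp_*$ it is stationary at $(0,1)$. So $S$ and the maximizer $(\tau,H)$ are analytic near $\bp_*$, and $\partial_a^2S>0$. Let $\Gamma_\bp$ be the graph over $[x_0,x_1]$ which starts at $(x_0,y_0)$ and has slope $-\varphi'(\tau+Hx)$. Stationarity means that it ends at $(x_1,y_1)$ and that $\int_{\Gamma_\bp}x\,dy=a$.

We number the pieces $\lambda_1,\lambda_2,\dots$ of a chain from right to left, and write $[n_j,n_{j-1}]$ for the range of abscissae of $\lambda_j$.

\begin{thm}\label{llt}
Let $\delta$ be small. The following statements hold as $R\to\infty$, uniformly over $|\bp-\bp_*|\le\delta$ with $Rz_0,Rz_1\in\Z^2$ and $R^2a\in\Z$.

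\noindent{\rm(a)} The admissible chains with data $\bp$ have total weight
\[
R^{-2}\,\psi(\bp)\,\e^{-RS(\bp)}(1+o(1)),
\]
where $\psi$ is continuous and positive.

\noindent{\rm(b)} For such a chain $\chi$, sampled proportionally to $w$, the variable $R^{-1/2}d_H(\chi,R\Gamma_\bp)$ is tight.

\noindent{\rm(c)} Let $f$ be continuous, and let $g$ be a function of $l$ pieces, bounded by a polynomial in their diameters. Then, in probability,
\begin{equation}\label{lln}
\frac1R\sum_jf\Bigl(\frac{n_j}R\Bigr)g(\lambda_{j+1},\dots,\lambda_{j+l})-\int_{x_0}^{x_1}f(x)\frac{E_{\tau+Hx}\,g}{\mu(\tau+Hx)}\,dx\longrightarrow0 .
\end{equation}
\end{thm}

\begin{thm}\label{vol}
Fix $M<\infty$ and $h\ge0$. Uniformly over droplets with $|F|=N\to\infty$ and $|D|\le M\sqrt N$, and over integers $n=\theta N+B+z\sqrt N$,
\begin{align}
\sqrt N\,\PP_D(X=n)&=(2\pi\sigma^2)^{-1/2}\,\e^{-z^2/2\sigma^2}+o(1),\label{vol1}\\
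\sqrt N\,\PP_D(X=n)&\le C\e^{-h\max(z,0)}.\label{vol2}
\end{align}
\end{thm}

\subsection{The variational problem}
Write $z\wedge z'=xy'-yx'$. Along a curve with data $\bp$, the rotation invariant integral $\frac12\int z\wedge dz$ equals $\mathfrak a(\bp)=a-\frac12(x_1y_1-x_0y_0)$.

Consider points $\bar u^i$ near $(b,-b)$ and small vectors $\bar V^i$, both in frame $i$, numbers $a_1,a_2,a_3$ near $a_*$, and a small number $e$. Let $\bp_i=(\bar u^{i-1}+\bar V^{i-1},\bar u^i,a_i)$, read in frame $i$, where $a_4$ is defined by
\begin{equation}\label{constraint}
\sum_i\Bigl(\mathfrak a(\bp_i)+\tfrac12\,\bar u^i\wedge\bar V^i\Bigr)+e=|\K| .
\end{equation}
Then $\cF=\sum_iS(\bp_i)$ is an analytic function of these variables. For a necklace we take $\bar u^i=u^i/R$ and $\bar V^i=V(\zeta_i)/R$. Condition (N3) is then \eqref{constraint}, with a number $e$ which depends only on the junctions and satisfies
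\begin{equation}\label{ebound}
|e|\le Cd^2/R^2,\qquad d=\sum_i\diam\zeta_i .
\end{equation}
Let $\Phi(s_1,s_2,\by)$, where $\by=(s_3,s_4,a_1,a_2,a_3)$, be the value of $\cF$ for $\bar u^i=(s_i,-b)$, $\bar V^i=0$ and $e=0$.

For small $\bc\in\R^2$, the curve $\bc+\partial\K$ crosses the line $y=-b$ of frame $i$ at a point $(s_i(\bc),-b)$ near $(b,-b)$. These points cut it into four arcs, whose data $\bp_i(\bc)$ satisfy \eqref{constraint} with $\bar V^i=0$ and $e=0$. Let $\by(\bc)$ be the corresponding value of $\by$. If $\bc=(c_1,c_2)$ in frame $i$, then the $i$-th arc is $\Gamma_{\bp_i(\bc)}$, with $\tau=-c_1$ and $H=1$.

\begin{lem}\label{var}
{\rm(a)} At the point given by $\bc+\partial\K$ we have $\cF=2|\K|$, and the derivatives of $\cF$ in the $\bar u^i$ and in $a_1,a_2,a_3$ vanish. The gradient in $\bar V^i$ is $-t_i(\bc)$, where $t_i$ is continuous and $t_i(0)=t_*$.

\noindent{\rm(b)} Near $0$, the map $\bc\mapsto(s_1(\bc),s_2(\bc))$ is a diffeomorphism. Near $(b,b,\by(0))$, the Hessian of $\Phi$ in $\by$ is positive definite.
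\end{lem}

\begin{proof}
(a) On the $i$-th arc $\varphi(x-c_1)=c_2-y$. Differentiating \eqref{S}, we find
\[
d(S-\mathfrak a)=(\tfrac12z_1-\bc)\wedge dz_1-(\tfrac12z_0-\bc)\wedge dz_0 .
\]
This expression does not depend on the frame. Summing over $i$ and using \eqref{constraint} at fixed $e$, we get $d\cF=-\sum_i(\bar u^i-\bc)\wedge d\bar V^i$. For $\bc=0$ we have $(b,-b)\wedge V=t_*\cdot V$. The formula also shows that $\cF$ is constant in $\bc$, and $4S(\bp_*)=8(a_*+b^2)=2|\K|$.

(b) With $\bc$ written in frame $1$, we have $s_1=b+c_1-c_2$ and $s_2=b+c_1+c_2$ to first order. This gives the first claim.

In the definition of $\Phi$, the $i$-th arc runs from $(-b,-s_{i-1})$ to $(s_i,-b)$, and \eqref{constraint} reads $\sum_i(a_i+bs_i)=|\K|$. Since $\partial_a^2S>0$, the Hessian of $\Phi$ in $(a_1,a_2,a_3)$ is positive definite. At the minimum over these variables the four values of $H$ coincide, so this minimum equals
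\[
\max_{H,\tau_1,\dots,\tau_4}\Bigl\{H|\K|+\sum_i\Bigl(-Hbs_i+\tau_i(s_{i-1}-b)+\int_{-b}^{s_i}\varphi(\tau_i+Hx)\,dx\Bigr)\Bigr\}.
\]
Put $s_i=b+\epsilon_i$ and $H=1+\eta$. The linear terms vanish, and the quadratic terms are
\[
\sum_i\Bigl(\tau_i(\epsilon_{i-1}-\epsilon_i)-\tau_i^2-\tfrac12\epsilon_i^2-2b\eta\epsilon_i-\tfrac12m_2\eta^2\Bigr),
\qquad m_2=\int_{-b}^bx^2|\varphi''|\,dx\le2b^2 .
\]
Let $U=\epsilon_1+\epsilon_3$ and $U'=\epsilon_2+\epsilon_4$. The maximum over $\eta$ and the $\tau_i$ is
\[
-\tfrac12UU'+\frac{b^2}{2m_2}(U+U')^2\ \ge\ \tfrac14\bigl(U^2+U'^2\bigr).
\]
For $\epsilon_1=\epsilon_2=0$ this is positive definite in $(\epsilon_3,\epsilon_4)$, which proves the second claim.
\end{proof}

\subsection{Droplets of a given area}
\begin{thm}\label{area}
There are $\Psi_0>0$ and $\beta\ge0$ such that
\[
Z_N=\Psi_0\,N^{-5/4}\,\e^{-\kappa\sqrt N}(1+o(1)).
\]
Under $\mathsf P_N$, the ratio $B/\sqrt N$ tends to $\beta$ in probability, and $\Delta(R)/\sqrt R$ is tight in $(0,\infty)$.
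\end{thm}

\begin{proof}
\step1 \emph{Translations.} Let $g_0\ge0$ be continuous with $\int g_0=1$, supported in a neighbourhood of $0$ much smaller than $\epsilon_0$ and $\delta$. Give a droplet the weight $W(D)\,g_0(\text{centre}/R)$. The sum over its translates is $R^2W(D)(1+o(1))$, uniformly in the droplet. By Theorem~\ref{neck},
\begin{equation}\label{sum}
R^2Z_N(1+o(1))=\sum\Theta\prod_iw(\chi_i)w(\zeta_i)+O\bigl(\e^{-(2|\K|+c)R}\bigr).
\end{equation}
The sum is over sequences satisfying (N1)--(N3). Here $\Theta=g_0(\text{centre}/R)$ if (N4) holds, and $\Theta=0$ otherwise.

\step2 \emph{Laplace's method.} Fix the junctions up to translation, the abscissae $Rs_i\in\Z$ of the points $u^i$, and the integers $R^2a_1,R^2a_2,R^2a_3$. The level $\ell$ then fixes the ordinates, and $|\bar u^i-(s_i,-b)|\le Cd/R$. Condition (N3) fixes $R^2a_4$, which is an integer because closed lattice walks have integer area. By Theorem~\ref{llt}(a), the four chains have total weight
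\[
R^{-8}\,\e^{-R\cF}\prod_i\psi(\bp_i)\,(1+o(1)).
\]
Define $\bc$ by $(s_1,s_2)=(s_1(\bc),s_2(\bc))$, and write $\by=\by(\bc)+\tilde\by/\sqrt R$. Under (N1) and (N2), the first derivatives of $\cF$ are within $C\delta$ of their values at $\partial\K$, and $d\le4\delta R$. For small $\delta$, Lemma~\ref{var} and \eqref{ebound} therefore give
\begin{equation}\label{dom}
R\cF\ge2|\K|R+c|\tilde\by|^2-\sum_it_*\cdot V(\zeta_i)-\nu d .
\end{equation}
For fixed $\bc$, $\tilde\by$ and junctions, they give
\[
R\cF=2|\K|R+\tfrac12\,\tilde\by\cdot\Phi_{\by\by}(\bc)\tilde\by-\sum_it_i(\bc)\cdot V(\zeta_i)+o(1).
\]
In the same limit, the average of $\Theta$ over the chains tends to $g_0(\bc)$, by Theorem~\ref{llt}(b). Where $g_0(\bc)>0$, the bounds on the data and on the junction diameters in (N1) and (N2) hold for large $R$.

The variables $(s_1,s_2,\tilde\by)$ run over a grid of vanishing mesh with $R^{4+6-5/2}$ points per unit volume. By \eqref{dom} and \eqref{tail}, dominated convergence applies. The sum in \eqref{sum} is thus asymptotic to $R^{-1/2}\e^{-2|\K|R}$ times
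\[
\int g_0(\bc)\,\frac{(2\pi)^{5/2}}{\sqrt{\det\Phi_{\by\by}(\bc)}}\ \prod_i\Bigl(\psi(\bp_i(\bc))\sum_\zeta w(\zeta)\e^{t_i(\bc)\cdot V(\zeta)}\Bigr)\,ds_1\,ds_2\ \in(0,\infty).
\]
This proves the formula for $Z_N$. It also shows that the normalized sum in \eqref{sum} induces on translation classes a law which is $o(1)$-close to $\mathsf P_N$ in total variation. Under the normalized sum, $d$ is tight and $\tilde\by$ converges in law to a mixture of non-degenerate Gaussian vectors.

\step3 \emph{Shape.} By Step~2 the variables $\sqrt R\,|\bp_i-\bp_i(\bc)|$ are tight. Since $\Gamma_\bp$ depends smoothly on $\bp$ and $\gamma$ crosses all eight elements, Theorem~\ref{llt}(b) shows that $\Delta(R)/\sqrt R$ is bounded in probability.

Conversely, the points $u^i$ lie on $\gamma$, and the lines $y=-b$ are transversal to $\partial\K$. So if $\gamma$ is within $\epsilon\sqrt R$ of $R(\bc'+\partial\K)$, then $|s_i-s_i(\bc')|\le C(\epsilon/\sqrt R+d/R)$ for all $i$. The same bound follows for $|\bc-\bc'|$, and then for $|s_3-s_3(\bc)|$. Hence the first coordinate of $\tilde\by$ is at most $C(\epsilon+d/\sqrt R)$ in modulus. The limiting probability of this tends to zero with $\epsilon$.

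\step4 \emph{The boundary term.} Fix $r$ and a small $\epsilon>0$. Consider a piece of $\chi_i$ at distance more than $\epsilon R$ from the junctions, and the cells in its vertical strip which lie within $r$ of $\chi_i$. Such a cell belongs to $F$ exactly when it lies in the region above the piece. So the contribution of these cells to $B_r$ is a fixed, polynomially bounded function of the piece and of its $r+1$ neighbours on each side.

The rest of $B_r$ is at most $C(r)$ times the sum of the squared diameters of the junctions and of the pieces within $2\epsilon R$ of them. Apply \eqref{lln} to both parts and let $\epsilon\to0$. We find that $B_r/R-\beta_r(\bc)\to0$ in probability, for a continuous function $\beta_r$. The support of $g_0$ may be taken arbitrarily small, so $B_r/R\to\beta_r(0)$ under $\mathsf P_N$. By (F2), $\mathsf P_N(|D|>MR)\to0$ for large $M$. The convergence of $B/\sqrt N$ now follows from \eqref{Bbound} on letting $r\to\infty$.
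\end{proof}

\subsection{Proof of Theorems~\ref{A} and~\ref{B}}
By (F2), droplets with $|D|>M\sqrt N$ contribute at most $C\e^{-cM\sqrt n}$ to \eqref{rep}. We discard them, with $M$ large. For the others $B\le C\sqrt N$, by \eqref{Bbound}.

Put $N_0=n/\theta$, $N=N_0+y\sqrt{N_0}$ and $Z_*=\Psi_0N_0^{-5/4}\e^{-\kappa\sqrt{N_0}}$. For bounded $y$, Theorems~\ref{vol} and~\ref{area} give
\[
\frac{\sqrt{N_0}}{Z_*}\,Z_N\,\mathsf E_N\bigl[\PP_D(X=n)\bigr]=\frac{\e^{-\kappa y/2}}{\sqrt{2\pi\sigma^2}}\exp\Bigl\{-\frac{(\theta y+\beta)^2}{2\sigma^2}\Bigr\}+o(1).
\]
For $y\ge0$ the left side is at most $C\e^{-c\sqrt y}$, because $\sqrt N-\sqrt{N_0}\ge y/(1+\sqrt{1+y})$. For $y<0$ and $N\ge n$ we have $Z_N\le CZ_*\e^{\kappa|y|}$, while the variable $z$ of Theorem~\ref{vol} is at least $\theta|y|-C$. By \eqref{vol2} with $h$ large, the left side is then at most $C\e^{-|y|}$. Dominated convergence in \eqref{rep} yields \eqref{main}, with
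\[
\Psi=\Psi_0\,\theta^{1/4}\exp\Bigl\{\frac{\kappa\beta}{2\theta}+\frac{\kappa^2\sigma^2}{8\theta^2}\Bigr\}.
\]

These bounds also show that $y$ is tight given $|\cC|=n$. For bounded $y$ we have $R=R_n+O(1)$, and by \eqref{vol2} the conditional law of the droplet, given also $N$, has a bounded density with respect to $\mathsf P_N$. Theorem~\ref{B} therefore follows from the last assertion of Theorem~\ref{area}.\qed

\section{Local Limit Theorem for Chains}\label{chains}
In this section we prove Theorem~\ref{llt}. A tilt by the area turns a chain into a renewal process whose step law varies slowly in space. Real tilts give a central limit theorem, and a contraction estimate for the renewal equation makes it local.

\subsection{The tilted process}
Fix $x_0,x_1$, and regard chains over $[Rx_0,Rx_1]$ up to vertical translation. Let $Y$ be their vertical displacement. For $(\tau,H)$ near $(0,1)$ put $\tau_n=\tau+Hn/R$. A piece $\lambda$ which ends at abscissa $n$ gets the weight
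\[
r_n(\lambda)=w(\lambda)\exp\Bigl\{\tau_{n-k}\,y+\frac HR\,\alpha+\int_{n-k}^n\varphi(\tau_s)\,ds\Bigr\}\,\1_{\{\diam\lambda\le\delta R\}} .
\]
The product of these weights along an admissible chain is
\begin{equation}\label{tilt}
r(\chi)=w(\chi)\,\e^{\tau Y+HA/R-R\Lambda(\tau,H)},\qquad\Lambda(\tau,H)=-\int_{x_0}^{x_1}\varphi(\tau+Hx)\,dx .
\end{equation}
For $\diam\lambda\le\delta R$,
\[
\log\frac{r_n(\lambda)}{P_{\tau_n}(\lambda)}=\frac HR\Bigl(\alpha-ky-\tfrac12\varphi'(\tau_n)k^2\Bigr)+O\Bigl(\frac{k^3}{R^2}\Bigr).
\]
The modulus of this is at most $C(\diam\lambda)^2/R\le\frac\nu2\diam\lambda$, if $\delta$ is small. By \eqref{tail} there is a continuous function $q$ such that
\begin{equation}\label{mass}
m_n:=\sum_\lambda r_n(\lambda)=1+\frac HR\,q(\tau_n)+O(R^{-2}).
\end{equation}
Moreover, the probabilities $p_n=r_n/m_n$ satisfy
\begin{equation}\label{close}
\sum_\lambda|p_n(\lambda)-P_{\tau_n}(\lambda)|\,\e^{\nu\diam\lambda/4}\le C/R .
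\end{equation}

Let $\mathbf P$ be the law of the following process. Start from $n_0=Rx_1$, sample $\lambda_j$ from $p_{n_{j-1}}$, put $n_j=n_{j-1}-k(\lambda_j)$, and stop at the first index $T$ with $n_T\le Rx_0$. On $\{n_T=Rx_0\}$ the pieces form a chain $\chi$, and
\[
r(\chi)=\mathcal M\,\mathbf P(\chi),\qquad\mathcal M=\prod_{j<T}m_{n_j}\le C .
\]

\begin{lem}\label{llnP}
Under $\mathbf P$, for every $\epsilon>0$, the left side of \eqref{lln} exceeds $\epsilon$ in modulus with probability smaller than any power of $1/R$. This holds uniformly over compact sets of functions $f$.
\end{lem}

\begin{proof}
Replace the $j$-th summand by its conditional expectation given $\lambda_1,\dots,\lambda_j$. Grouping the indices modulo $l$, we write the error as a sum of $l$ martingales. Each has at most $CR$ increments, with bounded moments of all orders. By Burkholder's inequality the error is at most $R^{3/4}$, outside an event of the stated probability.

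By \eqref{close} the conditional expectation is $f(n_j/R)E_{\tau_{n_j}}g+O(1/R)$. The same is true of the summand
\[
f(n_j/R)\,\frac{E_{\tau_{n_j}}g}{\mu(\tau_{n_j})}\,(n_j-n_{j+1}),
\]
and these summands form a Riemann sum. With the stated probability all diameters are at most $R^{1/4}$, and the boundedly many terms at the left end are $o(R)$.
\end{proof}

\begin{lem}\label{total}
The sum of $r(\chi)$ over admissible chains is $\mathcal Z(x_0,x_1,\tau,H)+o(1)$, uniformly in the parameters, where $\mathcal Z$ is continuous and positive.
\end{lem}

\begin{proof}
The sum equals $\mathbf E[\mathcal M;\,\mathcal A,\,n_T=Rx_0]$, where $\mathcal A$ is the height condition in the definition of admissibility. By \eqref{mass} and Lemma~\ref{llnP}, $\mathcal M$ approaches $\exp\{H\int_{x_0}^{x_1}(q/\mu)(\tau+Hx)\,dx\}$ in probability.

The event $\mathcal A$ is decided when the process first passes below $bR/2$. Until then, by \eqref{drift} and \eqref{close}, the increments $y(\lambda_j)$ have conditional means at least $c$, and the diameters have exponential tails. So $\lambda_j$ violates the condition with probability at most $C\e^{-cj}$. Hence $\mathbf P(\mathcal A)$ approaches the probability that an infinite sequence of independent pieces of law $P_{\tau+Hx_1}$ never rises above its terminal point. This probability is continuous in the parameters. It is positive, since the sequence may begin with many copies of the path ``right, up, right''.

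Finally, condition on the process until it first comes within $R^{1/4}$ of $Rx_0$. With high probability it is then still at distance at least $R^{1/8}$. By \eqref{close}, its remaining steps agree with independent steps of law $P_{\tau+Hx_0}$ up to $O(R^{-1/2})$ in total variation. Steps with $k=1$ have probability at least $c$. By the renewal theorem, the conditional probability of $n_T=Rx_0$ is $1/\mu(\tau+Hx_0)+o(1)$.
\end{proof}

\subsection{Decay of the Fourier transform}
For $Rx_0\le n'\le n\le Rx_1$ and $\omega\in[-\pi,\pi]^2$, let $U(n',n)$ be the sum of $\e^{\mathrm i(\omega_1Y+\omega_2A)}$ over all chains over $[n',n]$, weighted by the product of the weights $r_j$ of their pieces. Put $U(n',n')=1$.

\begin{lem}\label{fourier}
If $n-n'\ge bR/2$, then
\[
|U(n',n)|\le C\exp\bigl\{-c\min(R\omega_1^2+R^3\omega_2^2,\,R)\bigr\}.
\]
In particular, the chains over $[n',n]$ with given $Y$ and $A$ have total $r$-weight at most $CR^{-2}$.
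\end{lem}

\begin{proof}
Removing the last piece, we get
\[
U(n',n)=\sum_{k\le n-n'}\hat r_n(k)\,U(n',n-k),\qquad
\hat r_n(k)=\sum_{\lambda:\,k(\lambda)=k}r_n(\lambda)\,\e^{\mathrm i(\omega_1+(n-k)\omega_2)y+\mathrm i\omega_2\alpha}.
\]
Let $\epsilon_n=\|\omega_1+n\omega_2\|^2+\omega_2^2$, where $\|\cdot\|$ is the distance to $2\pi\Z$. Consider the three paths with $k=3$ which rise in their two inner columns by $(1,1)$, $(2,1)$ and $(1,2)$. They are pieces, with $(y,\alpha)=(2,3)$, $(3,4)$ and $(3,5)$. Their phases differ by $\omega_1+(n-2)\omega_2$ and by $\omega_2$. Therefore
\[
\sum_k|\hat r_n(k)|\le1+C/R-c\,\epsilon_n .
\]
Also $\sum_{n-k<j\le n}\epsilon_j\le C\min(k,k^3\epsilon_n)$. By the exponential tails, for small $c'>0$,
\[
\sum_k|\hat r_n(k)|\exp\Bigl\{c'\sum_{n-k<j\le n}\epsilon_j\Bigr\}\le1+C/R-c\,\epsilon_n+Cc'\epsilon_n\le1+C/R .
\]
Induction on $n$ gives $|U(n',n)|\le C\exp\{-c'\sum_{n'<j\le n}\epsilon_j\}$.

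With $l=n-n'\ge bR/2$, the last sum is at least
\[
\sum_{n'<j\le n}\bigl(1-\cos(\omega_1+j\omega_2)\bigr)\ge l-\Bigl|\frac{\sin(l\omega_2/2)}{\sin(\omega_2/2)}\Bigr|\ge cR\min(R^2\omega_2^2,1).
\]
If $|\omega_1|\ge CR|\omega_2|$ with $C$ large, then moreover every $\epsilon_j$ is at least $\omega_1^2/4$. This proves the first claim, and Fourier inversion gives the second.
\end{proof}

\subsection{Proof of Theorem~\ref{llt}}
It is enough to argue along sequences for which $\bp$ converges. Let $(\tau,H)$ be the maximizer in \eqref{S}, so that $\nabla\Lambda(\tau,H)=(y_1-y_0,a)$. Let $\mathbf Q$ be the probability proportional to $r$ on admissible chains over $[Rx_0,Rx_1]$.

\step1 Apply \eqref{tilt} and Lemma~\ref{total} at the points $(\tau,H)+h/\sqrt R$, $h\in\R^2$. They show that the Laplace transform under $\mathbf Q$ of
\[
\Bigl(\frac{Y-R(y_1-y_0)}{R^{1/2}},\ \frac{A-R^2a}{R^{3/2}}\Bigr)
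\]
converges to that of a centred Gaussian vector with the non-degenerate covariance $\operatorname{Hess}\Lambda$. So the characteristic functions converge too. After conditioning on the pieces which decide $\mathcal A$, Lemma~\ref{fourier} bounds them. By Fourier inversion and dominated convergence,
\[
\mathbf Q\bigl(Y=R(y_1-y_0),\ A=R^2a\bigr)=\frac{1+o(1)}{2\pi R^2\sqrt{\det\operatorname{Hess}\Lambda}}.
\]
On this event $r(\chi)=w(\chi)\e^{RS(\bp)}$. This proves (a), with $\psi=\mathcal Z/(2\pi\sqrt{\det\operatorname{Hess}\Lambda})$.

\step2 By Step~1, the law of an admissible chain with data $\bp$ has density at most $CR^2$ with respect to $\mathbf P$. So Lemma~\ref{llnP} implies (c). For the same reason, with high probability all pieces have diameter at most $R^{1/4}$.

\step3 To a piece ending at $n$ attach the number $y+\int_{n-k}^n\varphi'(\tau_s)\,ds$. Up to sign, the vertical distance from a break point to $R\Gamma_\bp$ is the sum of these numbers between that point and either end of the chain. Under $p_n$ they have mean $O(1/R)$, by \eqref{drift} and \eqref{close}, and bounded variance. By Doob's inequality, over any interval $[n',n]$ the chains for which some partial sum exceeds $t\sqrt R$ in modulus have $r$-weight at most $C/t^2$.

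Now split a chain with data $\bp$ into the piece which covers $[0,1]$ and the two chains on its sides. The total $r$-weight of the possible middle pieces, over all their positions, is bounded. Apply Doob's bound to one side. The values of $Y$ and $A$ for the other side are then prescribed, so Lemma~\ref{fourier} gives a factor $CR^{-2}$. Thus a deviation above $t\sqrt R$ at some break point has probability at most $C/t^2$. Together with Step~2 this proves (b).\qed

\section{Local Limit Theorem for the Volume}\label{bulk}
It remains to prove Theorem~\ref{vol}. We use the following estimate from \cite[Chapter~9]{FMN}. Suppose that $N$ random variables, bounded by $1$ in modulus, have a dependency graph of degree less than $m$. Then the $j$-th cumulant of their sum is at most $2^{j-1}j^{j-2}Nm^{j-1}$ in modulus.

Let $r=(\log N)^2$, $X^r=\sum_{x\in F}\eta^r_x\ge X$ and $\bar X=X^r-\E_DX^r$. By (F2),
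\begin{equation}\label{trunc}
\PP_D(X^r\ne X)\le CN\e^{-cr},\qquad\E_DX^r=\theta N+B+o(1).
\end{equation}

\step1 \emph{Small frequencies.} Truncation at distance $|x-y|/3$ shows that $|\operatorname{Cov}(\eta^r_x,\eta^r_y)|\le C\e^{-c|x-y|}$. For cells farther than $r$ from $D$, this covariance differs by at most $C\e^{-cr}$ from the corresponding term of $\sigma^2$. Only $O(r^2\sqrt N)$ cells are within $4r$ of $D$. Hence $\operatorname{Var}X^r=\sigma^2N+o(N)$.

The variables $\eta^r_x$ have a dependency graph of degree at most $Cr^2$. By the cumulant bound, uniformly over bounded $u\in\mathbb C$,
\begin{equation}\label{gauss}
\E_D\,\e^{u\bar X/\sqrt N}=\exp\Bigl\{\frac{u^2\operatorname{Var}X^r}{2N}+O\Bigl(\frac{r^4}{\sqrt N}\Bigr)\Bigr\}\longrightarrow\e^{\sigma^2u^2/2}.
\end{equation}

\step2 \emph{Large frequencies.} Consider the cells $x\in F$ which belong to a fixed sublattice of spacing $3$ and are farther than $2r$ from $D$. Call $x$ a \emph{switch} if the ring of eight bonds around $x$ is open and the upper, lower and left bonds at $x$ are closed. The only occupied circuit which can then cross the right bond at $x$ is the boundary of the cell $x$. Call a switch \emph{active} if no other occupied circuit within distance $r$ surrounds it.

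Condition on all bonds except the right bonds of the switches. This determines the number $T$ of active switches, and $X^r$ becomes a constant plus a binomial variable with parameters $T$ and $p$.

A switch whose ring is joined to infinity is active, so $\E_DT\ge cN$. The indicators of being an active switch split into $Cr^2$ families, each consisting of independent variables. By Hoeffding's inequality, $\PP_D(T<cN)\le C\e^{-cN/r^4}$. With \eqref{gauss} we obtain, for $|\omega|\le\pi$,
\begin{equation}\label{high}
\bigl|\E_D\,\e^{(h/\sqrt N+\mathrm i\omega)\bar X}\bigr|\le C\e^{-cN\omega^2}+C\e^{h\sqrt N-cN/r^4}.
\end{equation}

\step3 \emph{Inversion.} We have
\[
\PP_D(X^r=n)=\frac1{2\pi}\int_{-\pi}^{\pi}\e^{-(h/\sqrt N+\mathrm i\omega)(n-\E_DX^r)}\ \E_D\,\e^{(h/\sqrt N+\mathrm i\omega)\bar X}\,d\omega .
\]
For $h=0$, the estimates \eqref{trunc}--\eqref{high} give \eqref{vol1}, and hence \eqref{vol2} for $z\le0$. For general $h$ they give $\sqrt N\,\PP_D(X^r=n)\le C\e^{-hz}$. Since $X\le X^r$,
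\[
\PP_D(X=n)\le\PP_D(X^r=n)+\PP_D(X^r\ge n)^{1/2}\,\PP_D(X^r\ne X)^{1/2}.
\]
By \eqref{gauss} with $u=2h$, we have $\PP_D(X^r\ge n)\le C\e^{-2hz}$. Together with \eqref{trunc} this gives \eqref{vol2} for $z>0$.\qed

\end{document}
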